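\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{conv}[thrm]{Convention}
\newcommand{\veps}{\varepsilon}
\newcommand{\QH}{\boldsymbol{G}(\mathbb{H})}
\newcommand{\Sph}{\mathbb S}
\newcommand{\vol}{\,Vol_{\eta}}
\newcommand{\tM}{\tilde M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{abstract}
The qc Yamabe constant of a compact connected quaternionic contact (qc) manifold is proved to be smaller than that of the 3-Sasakian sphere, unless the manifold is globally qc conformal to the sphere. Hence the qc Yamabe problem always has a minimizing solution. With a natural extension of the qc scalar curvature, this includes the seven-dimensional structures which violate Duchemin's integrability condition. For locally spherical manifolds with positive qc Yamabe constant we prove the positive mass conjecture of Shi and Wang, uniformization by a convex cocompact group and, apart from the sphere, compactness of the set of solutions.
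\end{abstract}

\title[The qc Yamabe problem on compact qc manifolds]{The qc Yamabe problem on compact quaternionic contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The real, complex and quaternionic hyperbolic spaces induce on their ideal boundaries a conformal, a CR and a quaternionic contact (qc) structure, respectively. The curved version of the last geometry is due to O. Biquard \cite{Biq}. In all three cases a metric is given only up to a conformal factor, and the Yamabe problem asks for a factor which makes the scalar curvature constant.

A \emph{qc structure} on a manifold $M$ of dimension $4n+3$ consists of a distribution $H$ of rank $4n$ and a metric $g$ on $H$ such that, locally, $H$ is the common kernel of three 1-forms $\eta=(\eta^1,\eta^2,\eta^3)$ with
\[
d\eta^i|_H=2\omega_i,\qquad \omega_i=g(I_i\,\cdot,\cdot),
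\]
where the $I_i$ are orthogonal complex structures on $H$ and $I_1I_2=-I_2I_1=I_3$. The metric determines $\eta$ up to a rotation, and multiplying $g$ and $\eta$ by the same positive function is a \emph{qc conformal change}. Let $S$ be the qc scalar curvature, $\nabla f$ the horizontal gradient, and put
\[
Q=4n+6,\qquad 2^*=\frac{2Q}{Q-2},\qquad p=2^*-1,\qquad b=4\frac{Q+2}{Q-2}.
\]
The \emph{qc Yamabe functional} and the \emph{qc Yamabe constant} are
\begin{equation}\label{func}
\Upsilon_\eta(f)=\frac{\int_M(b|\nabla f|^2+Sf^2)\vol}{\big(\int_M|f|^{2^*}\vol\big)^{2/2^*}},\qquad
\lambda(M)=\inf_{0\neq f\in C^\infty(M)}\Upsilon_\eta(f).
\end{equation}
A positive minimizer $f$ gives a metric $f^{4/(Q-2)}g$ of constant qc scalar curvature.

The constant $\Lambda=\lambda(\Sph)$ of the standard sphere $\Sph=S^{4n+3}$ and its minimizers were found by Ivanov, Minchev and Vassilev \cite{IMV2}, who later classified all solutions on $\Sph$ \cite{IMV3}. W. Wang \cite{Wei} proved that $\lambda(M)\le\Lambda$ and that a minimizer exists when the inequality is strict. The closest predecessor of the present work is the theorem of Ivanov and Petkov \cite[Theorem~1.1]{IP}: \emph{if a compact qc manifold is not locally spherical, that is, not locally qc conformal to $\Sph$, then $\lambda(M)<\Lambda$.} In dimension seven both \cite{Wei} and \cite{IP} rest on the Biquard connection, which exists under Duchemin's integrability condition \cite{D}.

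Two classes of manifolds are left out. The first consists of the locally spherical ones. It is a large class, closed under connected sums \cite{SW}, and to our knowledge the problem has remained open for it; see the account in \cite{LS}. The second consists of the non-integrable structures in dimension seven. There qc distributions form an open set among all distributions of rank four, while integrability is the vanishing of a tensor $\sigma$, recalled in Section~\ref{seven}.

For the second class one must say what $S$ is. Every qc structure has a canonical complement $V$ of $H$, hence a family of Riemannian metrics $g\oplus\veps^{-2}\sum(\eta^i)^2$ with $V\perp H$. \emph{In dimension seven we define $S$ as the constant term of their scalar curvature,}
\begin{equation}\label{defS}
Scal\Big(g\oplus\veps^{-2}\sum(\eta^i)^2\Big)=-12\,\veps^{-2}+S+O(\veps^2).
\end{equation}
We show that this is the usual qc scalar curvature if $\sigma=0$, and that it always obeys the usual conformal transformation law. Our main result is

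\begin{thrm}\label{mainth}
Let $M$ be a compact connected qc manifold of dimension $4n+3$, $n\ge1$, not assumed integrable when $n=1$. Then $\lambda(M)<\Lambda$, unless $M$ is globally qc conformal to the standard sphere. In all cases $\lambda(M)$ is attained by a smooth positive function, so the qc Yamabe problem has a solution on $M$.
\end{thrm}

This is the qc counterpart of the combined theorems of Aubin \cite{Au} and Schoen \cite{Sch}. The corresponding CR statement is false in dimension three \cite{CMY}. As in \cite{Sch}, the locally spherical case depends on the sign of the \emph{mass}, the constant term of the Green function. Shi and Wang \cite{SW} conjectured that the qc mass is positive and posed the related uniformization problem. We settle both.

\begin{thrm}\label{unif}
Let $M$ be a compact connected locally spherical qc manifold with $\lambda(M)>0$.
\begin{enumerate}[a)]
\item The developing map $\Phi:\tM\to\Sph$ of the universal cover is injective.
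\item $M$ is qc conformal to $\Omega(\Gamma)/\Gamma$, where $\Gamma\cong\pi_1(M)$ is a convex cocompact subgroup of $PSp(n+1,1)$ and $\Omega(\Gamma)$ is its domain of discontinuity.
\item The mass is positive at every point, unless $M$ is qc conformal to $\Sph$.
\end{enumerate}
\end{thrm}

The Riemannian models are the theorems of Schoen and Yau \cite{SY} for a) and c), and of Izeki \cite{Iz} for b). Cheng, Chiu and Yang \cite{CCY} proved the CR versions of a) and c) in dimension at least seven, and in dimension five under an integrability assumption on the Green function. Cheng and Chiu \cite{CC} proved c) for five-dimensional spin manifolds; see also the survey \cite{Ch}. Our argument removes both extra assumptions and also proves the octonionic positive mass conjecture of \cite{SW2}, see Corollary~\ref{others}.

From \cite{SY,CCY} we take the plan of comparing the Green function $G$ of $\tM$ with the pull-back $h$ of the Green function of $\Sph$, by showing that a derivative of $G/h$ vanishes. In those papers this is done by integral estimates. Our key observation is a pointwise one. A central vector field of the quaternionic Heisenberg group pulls back to a smooth vector field $Y$ on all of $\tM$. The function $w=hY(G/h)$ extends smoothly across the poles of $h$, is annihilated by the qc Yamabe operator, and satisfies
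\[
|w|\le C\,G^{\frac{Q-6}{Q-2}}
\]
outside a compact set. Since $Q\ge6$, it is bounded, and the maximum principle forces $w=0$.

The non-integrable case is local. In Theorem~\ref{expansion} we construct test functions concentrating at a point $q$ with
\begin{equation}\label{expan}
\Upsilon_\eta(f^\veps)=\Lambda\Big(1-\frac{|\sigma(q)|^2}{120}\,\veps^2\Big)+O(\veps^3).
\end{equation}
We use parabolic normal coordinates as in \cite{JL3,Kunk,IP}, followed by a correction of the vertical coordinates which depends on $\sigma(q)$.

Finally, the positive mass controls all solutions and not only the minimizers. The next result is the analogue of Schoen's compactness theorem \cite{Sch2}. Unlike the two theorems above, it relies on a recent preprint, the classification of entire solutions by Li and Shi \cite{LS}.

\begin{thrm}\label{compact}
Let $M$ be as in Theorem~\ref{unif} and not qc conformal to $\Sph$. Then the set of metrics in the conformal class whose qc scalar curvature equals a given positive constant is compact in the $C^\infty$ topology.
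\end{thrm}

\begin{conv}\hfill
\begin{enumerate}[a)]
\item Manifolds are smooth and without boundary. Volume forms are usually omitted from integrals, and $c,C$ denote positive constants which may change from line to line.
\item The indices $a,b,c,d$ are horizontal and $i,j,k\in\{1,2,3\}$ are vertical. Repeated indices are summed. Horizontal vectors and covectors are identified by $g=\la\cdot,\cdot\ra$.
\end{enumerate}
\end{conv}

\section{Quaternionic contact manifolds}

Here we fix the notation and collect the known results to be used.

\subsection{The qc Yamabe operator}\label{operator}
The volume form is $Vol_\eta=4^{-n}\eta^1\wedge\eta^2\wedge\eta^3\wedge(d\eta^1)^{2n}$. We set $\triangle f=\dv\nabla f$ and $L=-b\triangle+S$. If $\bar g=f^{4/(Q-2)}g$, then
\begin{equation}\label{cov}
Vol_{\bar\eta}=f^{2^*}Vol_\eta,\qquad \bar Lu=f^{-p}L(fu).
\end{equation}
See \cite{IMV,SW}, and Proposition~\ref{conflaw} for non-integrable structures.

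The distribution $H$ is bracket generating of step two, so the standard subelliptic theory \cite{Ho,RS,CDG} applies. Thus $L$ is hypoelliptic and satisfies interior H\"older and Schauder estimates. On a compact $M$ the space $\{f\in L^2:\nabla f\in L^2\}$ embeds in $L^{2^*}$, and compactly in $L^r$ for $r<2^*$. Non-negative solutions of $\triangle u=Wu$ with bounded $W$ satisfy the Harnack inequality on compact subsets of a connected open set.

If $M$ is compact and connected and $\lambda(M)>0$, a conformal change by the first eigenfunction of $L$ makes $S>0$. By \eqref{cov}, $L$ is then invertible and obeys the comparison principle for every metric in the conformal class.

\subsection{The flat model and the sphere}\label{flat}
The quaternionic Heisenberg group $\QH$ is $\mathbb R^{4n}\times\mathbb R^3$ with the product $(x,z)(x',z')=(x+x',z^i+z'^i-\la I_ix,x'\ra)$. Its qc form and an orthonormal frame of its horizontal metric $g_0$ are
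\[
\Theta^i=dz^i+\vartheta^i,\quad \vartheta^i=\la I_ix,dx\ra,\qquad X_a=\partial_{x^a}-(I_ix)_a\,\partial_{z^i}.
\]
Here $S=0$ and $L_0=-b\sum X_a^2$. The dilations $\delta_\mu(x,z)=(\mu x,\mu^2z)$ are generated by $P=x^a\partial_{x^a}+2z^i\partial_{z^i}$. The gauge $\rho=(|x|^4+4|z|^2)^{1/4}$ defines a left-invariant distance $d$, with balls $B_r(y)$ and $B_r=B_r(0)$. Let $g_{\Sph}$ be the standard horizontal metric of $\Sph$ and $\mathcal G=PSp(n+1,1)$. We need the following facts; see \cite[Sections~2 and~3]{SW}, and also \cite{CO} for (S2) and \cite{IMV2} for (S4).
\begin{enumerate}[(S1)]
\item The Cayley transform identifies $\Sph$ with $\QH\cup\{\infty\}$, and $g_0=h_0^{4/(Q-2)}g_{\Sph}$, where $h_0$ is smooth and positive on $\QH$ and tends to $+\infty$ at $\infty$.
\item A qc conformal diffeomorphism between connected open subsets of $\Sph$ is the restriction of a unique element of $\mathcal G$.
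\item $\mathcal G$ contains the left translations, the dilations, and an inversion $\iota$ which exchanges $0$ and $\infty$ and satisfies $\iota^*g_0=\rho^{-4}g_0$. By the Iwasawa decomposition, each element of $\mathcal G$ has the form $\ell\circ\delta_\mu\circ k$, where $\ell$ is a left translation and $k$ lies in the compact subgroup $K$ preserving $g_{\Sph}$.
\item $L_0\rho^{2-Q}$ is a positive multiple $a_0$ of the Dirac mass at $0$. The function
\[
F=\big[(1+|x|^2)^2+4|z|^2\big]^{-(Q-2)/4}
\]
solves $L_0F=\beta F^p$, with $\beta=64n(n+2)$, and is an extremal of the sharp inequality $\Lambda\|f\|_{2^*}^2\le b\|\nabla f\|_2^2$ on $\QH$. Thus $\Lambda=\beta N^{2/Q}$, where $N=\int F^{2^*}$.
\end{enumerate}
We write $F_\veps=\veps^{-(Q-2)/2}F\circ\delta_{1/\veps}$. By (S2), each conformal chart of the universal cover $\tM$ of a connected locally spherical manifold extends to a qc conformal local diffeomorphism $\Phi:\tM\to\Sph$. This \emph{developing map} is unique up to composition with an element of $\mathcal G$.

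\subsection{The Green function and the mass}\label{mass}
Let $M$ be as in Theorem~\ref{unif} and $q\in M$. Identify a neighborhood of $q$ with $B_4$ by a conformal chart sending $q$ to $0$, and choose a metric $\hat g$ in the conformal class which equals $g_0$ there. Take $\chi\in C_c^\infty(B_4)$ with $\chi=1$ on $B_3$. For $x\in B_1$, the distribution $\hat L(\chi\, d(x,\cdot)^{2-Q})$ is $a_0$ times the Dirac mass at $x$ plus a smooth function $f_x$, which depends continuously on $x$. The Green function $G_x=\chi\, d(x,\cdot)^{2-Q}-\hat L^{-1}f_x$ is positive by the maximum principle, and
\begin{equation}\label{green}
G_x(y)=d(x,y)^{2-Q}+\psi(x,y),\qquad (x,y)\in B_1\times B_3,
\end{equation}
with $\psi$ continuous, and smooth in $y$. The \emph{mass} at $q$ in this chart is $\psi(0,0)$. After the inversion the metric $G_q^{4/(Q-2)}\hat g$ becomes $(1+\psi(0,0)\rho^{2-Q}+O(\rho^{1-Q}))^{4/(Q-2)}g_0$, so this is the mass of \cite{SW}.

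\section{Locally spherical qc manifolds}\label{spherical}

In this section $M$ is as in Theorem~\ref{unif}. We fix a metric $g$ with $S\ge S_0>0$ and lift it to the universal cover $\pi:\tM\to M$.

\subsection{A maximum principle on the universal cover}

\begin{lemma}\label{maxpr}
Let $E\subset\tM$ be closed and discrete, possibly empty. Suppose $w\in C^\infty(\tM\setminus E)$ is bounded below, satisfies $Lw=0$, and tends to $+\infty$ at each point of $E$. Then $w\ge0$.
\end{lemma}
\begin{proof}
Choose $0\le\chi\in C_c^\infty(\tM)$ whose translates $\chi_\gamma=\chi\circ\gamma^{-1}$, $\gamma\in\pi_1(M)$, sum to $1$. If $|\gamma|$ is a word length, then $r=\sum|\gamma|\chi_\gamma$ is a proper non-negative function. When the supports of $\chi_\gamma$ and $\chi_{\gamma_0}$ meet, $\gamma_0^{-1}\gamma$ lies in a fixed finite set. Therefore $\triangle r=\sum(|\gamma|-|\gamma_0|)\triangle\chi_\gamma$ is bounded on the support of $\chi_{\gamma_0}$, uniformly in $\gamma_0$. After adding a constant to $r$ we have $Lr\ge0$.

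For $\veps>0$ the function $w+\veps r$ attains its minimum outside $E$. If the minimum were negative, we would have $L(w+\veps r)<0$ at that point. Hence $w+\veps r\ge0$, and we let $\veps\to0$.
\end{proof}

\subsection{Injectivity of the developing map}
Fix $o\in\tM$ and a developing map with $\Phi(o)=\infty$. The set $E=\Phi^{-1}(\infty)$ is closed and discrete. Define $h>0$ on $\tM\setminus E$ by
\[
\Phi^*g_0=h^{4/(Q-2)}g .
\]
By \eqref{cov} and (S1), $Lh=0$ and $h$ tends to $+\infty$ at each point of $E$.

\begin{lemma}\label{minG}
There is a smooth solution $G$ of $LG=0$ on $\tM\setminus\{o\}$ such that $G-h$ extends smoothly across $o$, $G$ is bounded outside each neighborhood of $o$, and $0<G\le h$.
\end{lemma}
\begin{proof}
Let $\chi$ be a cut-off function equal to $1$ near $o$ whose support contains no other point of $E$. Then $f=L(\chi h)$, extended by zero at $o$, lies in $C_c^\infty(\tM)$. The Lax--Milgram theorem gives a solution of $Lu=f$ in the completion of $C^\infty_c(\tM)$ with respect to $\int(b|\nabla u|^2+Su^2)$, and $u$ is smooth. Testing with $(\pm u-m)_+$, where $m=\sup|f|/S_0$, shows that $|u|\le m$. Put $G=\chi h-u$. Lemma~\ref{maxpr} applies to $G$ and to $h-G=(1-\chi)h+u$, so $0\le G\le h$. The Harnack inequality gives $G>0$.
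\end{proof}

The central field $Z=\partial/\partial z^1$ generates a one-parameter subgroup of $\mathcal G$, so it extends smoothly to $\Sph$. Thus $Y=\Phi^*Z$ is a smooth vector field on the whole of $\tM$. Consider the operator with smooth coefficients
\[
\mathcal Df=Yf+\frac1{2^*}(\dv Y)f .
\]
Since $Z$ preserves $Vol_\Theta$, we have $\dv(h^{2^*}Y)=0$. Hence
\begin{equation}\label{Dh}
\mathcal Df=h\,Y(f/h)\qquad\text{on }\tM\setminus E.
\end{equation}
As $Z$ commutes with $L_0$, it follows from \eqref{cov} and \eqref{Dh} that $L\mathcal Df=0$ whenever $f$ is a smooth solution of $Lf=0$ on an open set. At the points of $E$ this holds by continuity. The decisive step is the next estimate.

\begin{lemma}\label{key}
Outside a compact subset of $\tM$ we have $|\mathcal DG|\le C\,G^{(Q-6)/(Q-2)}$.
\end{lemma}
\begin{proof}
Cover $M$ by finitely many open sets $U'\Subset U$, where each $U$ is a connected and simply connected domain of a conformal chart into $\Sph$. Consider a component of $\pi^{-1}(U)$ which does not contain $o$, and identify it with $U\subset\Sph$ through $\pi$ and the chart. Under this identification $g$ and $L$ do not depend on the component, and neither will the constants below.

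The Harnack inequality and the interior estimates give
\begin{equation}\label{harn}
\sup_{U'}G\le C\inf_{U'}G,\qquad |dG|\le CG\quad\text{on }U',
\end{equation}
where the norm is that of the round Riemannian metric. By (S2) and (S3), $\Phi=\ell\circ\delta_\mu\circ k$ on $U$. Consequently
\[
Y=\mu^{-2}k^*Z,\qquad h^{4/(Q-2)}g=\mu^2(h_0\circ k)^{4/(Q-2)}g_{\Sph}.
\]
The first formula and the compactness of $K$ yield $|Y|+|\dv Y|\le C\mu^{-2}$ on $U'$. Since $k$ is an isometry, $k(U')$ contains a point whose distance from $\infty$ is at least a third of the diameter of $U'$. The second formula therefore yields $\inf_{U'}h\le C\mu^{(Q-2)/2}$. From $G\le h$ and \eqref{harn} we get $\mu^{-2}\le CG^{-4/(Q-2)}$ on $U'$, so that
\[
|\mathcal DG|\le C\mu^{-2}G\le C\,G^{1-\frac4{Q-2}}\qquad\text{on }U'.
\]
We have omitted only finitely many lifts of the sets $U'$, and they are relatively compact.
\end{proof}

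\begin{proof}[Proof of Theorem~\ref{unif} a)]
Let $w=\mathcal DG$. By \eqref{Dh}, $\mathcal Dh=0$, so near $o$ we have $w=\mathcal D(G-h)$, which is smooth across $o$. Thus $w$ is a smooth solution of $Lw=0$ on all of $\tM$. It is bounded by Lemmas~\ref{minG} and~\ref{key}, because $Q\ge6$. Lemma~\ref{maxpr}, applied to $\pm w$, gives $w=0$. That is, $Y(G/h)=0$.

The map $\Phi$ identifies a punctured neighborhood of $o$ with a set $\{\rho>R\}\subset\QH$. There $\partial_{z^1}(G/h)=0$, and $G/h\to1$ as $\rho\to\infty$. If $|x|>R$, the whole line through $(x,z)$ in the direction $z^1$ lies in this set, so $G=h$ on it. The non-negative solution $h-G$ thus has a zero in the connected set $\tM\setminus E$. By the Harnack inequality,
\begin{equation}\label{Gh}
G=h .
\end{equation}
Since $G$ is locally bounded away from $o$, we conclude that $E=\{o\}$. The point $o$ was arbitrary and developing maps differ by elements of $\mathcal G$, so $\Phi$ is injective.
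\end{proof}

\subsection{The holonomy group}
Let $\mathbb B\subset\mathbb H^{n+1}$ be the open unit ball. The domain of discontinuity $\Omega(\Gamma)$ of a discrete group $\Gamma\subset\mathcal G$ is the complement in $\Sph$ of the set of accumulation points of an orbit in $\mathbb B$. It is the largest open subset of $\Sph$ on which $\Gamma$ acts properly discontinuously. The quotient $(\mathbb B\cup\Omega(\Gamma))/\Gamma$ is Hausdorff, and $\Gamma$ is \emph{convex cocompact} if this quotient is compact; see \cite{Bow}. For $x\in\mathbb B$ the metrics
\[
g_x(y)=\frac{1-|x|^2}{|1-\la y,x\ra_{\mathbb H}|^2}\,g_{\Sph}(y),\qquad y\in\Sph,
\]
satisfy $\gamma^*g_x=g_{\gamma^{-1}x}$ for $\gamma\in\mathcal G$, cf.\ \cite[Section~2]{SW}. In particular they all have the same constant qc scalar curvature $S_1>0$.

\begin{proof}[Proof of Theorem~\ref{unif} b)]
Identify $\tM$ with $\Omega=\Phi(\tM)$. By (S2) the deck group becomes a subgroup $\Gamma\subset\mathcal G$. It acts properly discontinuously on $\Omega$, so it is discrete and $\Omega\subset\Omega(\Gamma)$. Choose a compact set $\Omega_0\subset\Omega$ with $\Gamma\Omega_0=\Omega$.

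Let $x\in\mathbb B$ and write $g_x=\varphi^{4/(Q-2)}g$ on $\Omega$. Then $\varphi(\gamma y)^{4/(Q-2)}g(y)=g_{\gamma^{-1}x}(y)$. The orbit of $x$ accumulates only on $\Sph\setminus\Omega$, so the right-hand side tends to zero, uniformly for $y\in\Omega_0$, as $\gamma$ leaves finite sets. Hence $\varphi$ attains its maximum at a point $\gamma y$ with $y\in\Omega_0$. At this point $S_0\varphi\le L\varphi=S_1\varphi^p$, which gives
\[
g_{\gamma^{-1}x}(y)\ge (S_0/S_1)\,g(y)\ge c\,g_{\Sph}(y)
\]
with $c$ independent of $x$. In other words, $\gamma^{-1}x$ belongs to
\[
\mathcal C=\big\{x'\in\overline{\mathbb B}:\ 1-|x'|^2\ge c\,|1-\la y,x'\ra_{\mathbb H}|^2\ \text{ for some }y\in\Omega_0\big\}.
\]
This set is compact and $\mathcal C\cap\Sph=\Omega_0$. Thus $\Gamma\mathcal C=\mathbb B\cup\Omega$, and $(\mathbb B\cup\Omega)/\Gamma$ is a compact dense subset of $(\mathbb B\cup\Omega(\Gamma))/\Gamma$. It follows that $\Omega=\Omega(\Gamma)$ and that $\Gamma$ is convex cocompact.
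\end{proof}

\subsection{The mass and the qc Yamabe constant}

\begin{proof}[Proof of Theorem~\ref{unif} c)]
If $M$ is simply connected, then $\Phi$ is a diffeomorphism onto $\Sph$. Suppose it is not. In the notation of Subsection~\ref{mass} write $\hat g=\phi^{4/(Q-2)}g$. Take $o\in\pi^{-1}(q)$ and let $\Phi$ be the developing map which near $o$ is the chart followed by $\iota$. Then $h=\phi\rho^{2-Q}$ near $o$. The function
\[
w=(\phi G_q)\circ\pi-h
\]
solves $Lw=0$ and equals $\phi\,\psi(0,\cdot)$ near $o$. By \eqref{Gh} and Lemma~\ref{minG}, it is bounded below and tends to $+\infty$ at each point of the non-empty set $\pi^{-1}(q)\setminus\{o\}$. Lemma~\ref{maxpr} gives $w\ge0$, and the Harnack inequality gives $w(o)>0$.
\end{proof}

We carry out Schoen's test function argument \cite{Sch} in its dual form, as is done for instance in \cite{HY}.

\begin{prop}\label{strict}
If the mass at some point $q$ is positive, then $\lambda(M)<\Lambda$.
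\end{prop}
\begin{proof}
We work with $\hat g$. Choose $r<1$ such that $\psi\ge c$ on $B_r\times B_r$, and $\chi\in C_c^\infty(B_r)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Put $f=\chi F_\veps^p$, $u=\hat L^{-1}f$ and $e=\int fu=\int u\hat Lu$. H\"older's inequality gives $e\le N^{1-1/2^*}\|u\|_{2^*}$, whence
\begin{equation}\label{dual}
\lambda(M)\le e\,\|u\|_{2^*}^{-2}\le N^{1+2/Q}/e .
\end{equation}
By (S4), $a_0^{-1}\int d(x,y)^{2-Q}F_\veps^p(y)\,dy=\beta^{-1}F_\veps(x)$, since the two sides have the same image under $L_0$ and vanish at infinity. Using \eqref{green} and $\chi(x)\chi(y)\ge\chi(x)+\chi(y)-1$, we obtain
\[
e=\frac1{a_0}\iint G_x(y)f(x)f(y)\ge\frac1\beta\int_{\QH}(2\chi-1)F_\veps^{2^*}+c\Big(\int f\Big)^2\ge\frac N\beta-C\veps^Q+c\,\veps^{Q-2}.
\]
For small $\veps$ we have $e>N/\beta$, and \eqref{dual} becomes $\lambda(M)<\beta N^{2/Q}=\Lambda$.
\end{proof}

\begin{cor}\label{others}
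Let $M$ be a compact connected spherical CR manifold of dimension $2m+1\ge5$, or a compact connected octonionic contact manifold, with positive Yamabe constant. Then its developing map is injective. Unless $M$ is equivalent to the model sphere, its mass is positive everywhere and its Yamabe constant is smaller than that of the sphere.
\end{cor}
\begin{proof}
The proofs of Theorem~\ref{unif} a), c) and Proposition~\ref{strict} use only Subsection~\ref{operator}, the facts (S1)--(S4) with some positive constants $b$ and $\beta$, a central vector field on the model group, and $Q\ge6$. In the CR case these hold with $\mathcal G=PU(m+1,1)$ and $Q=2m+2$, see \cite{JL1,JL2,CCY}. Octonionic contact manifolds are always locally spherical, and the same facts hold with $\mathcal G=F_{4(-20)}$ and $Q=22$; see \cite{SW2}, and \cite{CLZ} for the extremality of $F$.
\end{proof}

\section{Non-integrable qc structures in dimension seven}\label{seven}

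In this and the next section $n=1$, so $Q=10$, $2^*=5/2$ and $b=6$. The forms $\omega_i$ span the bundle $\Lambda^+$ of self-dual 2-forms on $H$. Given an oriented orthonormal frame $e_a$ of $H$, we rotate $\eta$ so that the numbers $\omega^i_{ab}=\omega_i(e_a,e_b)$ are the standard constants.

\subsection{The vertical distribution and the connection}
The following construction of $V$ and $\sigma$ is Duchemin's \cite{D}. For a complement $V$ of $H$, with frame $\xi_i$ dual to $\eta^i$, put
\[
\alpha_{ij}=-(\xi_j\lrcorner\, d\eta^i)|_H,\qquad \sigma_{ij}=\tfrac12(\alpha_{ij}+\alpha_{ji}),\qquad|\sigma|^2=\sum_{i,j}|\sigma_{ij}|^2 .
\]
The symmetric part $\sigma$ is a tensor under rotations of $\eta$. Replacing $\xi_j$ by $\xi_j+v_j$, with $v_j\in H$, subtracts $I_iv_j+I_jv_i$ from $\sigma_{ij}$. This expression is injective in $v$, as its diagonal shows. Hence exactly one complement minimizes $|\sigma|$, and it is characterized by
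\begin{equation}\label{norm}
I_i\sigma_{ij}=0,\qquad j=1,2,3.
\end{equation}
From now on $V$ is this complement. Applying $I_j$ to \eqref{norm} gives $\sigma_{ii}=0$. The structure is \emph{integrable} if $\sigma\equiv0$, and the $\xi_i$ are then the Reeb vector fields.

Define a metric connection on $H$ by requiring that $\nabla_XX'-\nabla_{X'}X=[X,X']_H$ for $X,X'\in H$, and that $X\mapsto\nabla_\xi X-[\xi,X]_H$ be symmetric for $\xi\in V$. Extend it to $V$ through the isomorphism $\xi_i\mapsto\omega_i$ with $\Lambda^+$. For $\sigma\equiv0$ this is the Biquard connection. Let $R$ be its curvature and $S^h=\la R(e_a,e_b)e_b,e_a\ra$.

Let $\theta^a,\eta^i$ be the coframe dual to $e_a,\xi_i$. We denote the structure functions of the frame by $C^{\,\cdot}_{\cdot\cdot}$, so that $C^i_{ab}=-2\omega^i_{ab}$ and $C^j_{ai}=-\alpha_{ji}(e_a)$. We call the frame \emph{normal at $q$} if the connection forms vanish at $q$. Then $C_{ab}^c(q)=0$.

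\begin{lemma}\label{torsion}
In a frame normal at $q$ we have $\alpha_{ij}(q)=\sigma_{ij}(q)$. Consequently the torsion forms of $\nabla$ are
\begin{equation}\label{tors}
\mathcal T^a=T_{iab}\,\eta^i\wedge\theta^b+\tfrac12T^a_{jk}\,\eta^j\wedge\eta^k,\qquad
\mathcal T^i=2\omega_i+\sigma_{ij}\wedge\eta^j+\tfrac12T^i_{jk}\,\eta^j\wedge\eta^k,
\end{equation}
where $T_{iab}=T_{iba}$, and $\omega_i$, $\sigma_{ij}$ are extended by zero on $V$.
\end{lemma}
\begin{proof}
At $q$ we have $d\omega_i|_H=0$, so the restriction of $d(d\eta^i)=0$ to $H$ reads $\alpha_{ij}\wedge\omega_j=0$. Its Hodge dual is $I_j\alpha_{ij}=0$. By \eqref{norm} the skew part $\epsilon_{ijk}\gamma_k$ of $\alpha_{ij}$ satisfies the same equations. They say that any two of the vectors $I_1\gamma_1,I_2\gamma_2,I_3\gamma_3$ have sum zero, so all three vanish. The formulas \eqref{tors} follow from this and the definition of $\nabla$.
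\end{proof}

\subsection{The scalar curvature and its conformal change}

\begin{prop}\label{conflaw}
The expansion \eqref{defS} holds with $S=S^h-|\sigma|^2$. If $\tilde\eta=e^{2u}\eta$, then $\tilde\sigma_{ij}=\sigma_{ij}$ as 1-forms on $H$, and
\begin{equation}\label{Slaw}
e^{2u}\tilde S=S-24\triangle u-96|\nabla u|^2 .
\end{equation}
In particular \eqref{cov} holds for every seven-dimensional qc structure.
\end{prop}
\begin{proof}
A Riemannian metric with orthonormal frame $E_A$ and $[E_A,E_B]=c_{AB}^DE_D$ has scalar curvature
\[
2E_A(c_{AB}^B)-c_{AB}^Bc_{AD}^D-\tfrac12c_{AB}^Dc_{AD}^B-\tfrac14c_{AB}^Dc_{AB}^D .
\]
Apply this to the frame $e_a,\veps\xi_i$. Since $C^i_{ai}=0$ and $\frac12(C_{ai}^jC_{aj}^i+C_{ai}^jC_{ai}^j)=|\sigma|^2$, we obtain \eqref{defS} with
\begin{equation}\label{SC}
S=2e_a(C_{ab}^b)-C_{ab}^bC_{ac}^c-\tfrac12C_{ab}^cC_{ac}^b-\tfrac14C_{ab}^cC_{ab}^c+2\omega^i_{ab}C_{ai}^b-|\sigma|^2 .
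\end{equation}
Take a frame normal at $q$. From $\la\nabla_{e_b}e_b,e_a\ra=C_{ab}^b$ we get $S^h=2e_a(C_{ab}^b)$ at $q$. Moreover $C_{ai}^b(q)$ is symmetric in $a,b$. This proves $S=S^h-|\sigma|^2$.

Put $u_a=e_au$, $v_i=-I_i\nabla u$, $\tilde e_a=e^{-u}e_a$ and $\tilde\xi_i=e^{-2u}(\xi_i+v_i)$. Then $\tilde\alpha_{ij}=\alpha_{ij}+2(\delta_{ij}+I_iI_j)\nabla u$ has symmetric part $\sigma_{ij}$. So the $\tilde\xi_i$ span the canonical complement of $\tilde\eta$, and $\tilde\sigma=\sigma$.

It suffices to check \eqref{Slaw} at $q$, and by scaling we may assume $u(q)=0$. We have
\[
\tilde C_{ab}^c=e^{-u}(C_{ab}^c+K_{ab}^c),\qquad K_{ab}^c=-u_a\delta_{bc}+u_b\delta_{ac}+2\omega^i_{ab}v_i^c .
\]
The identities $\omega^i_{ab}v_i^b=-3u_a$ and $\la I_iv_j,I_jv_i\ra=-3|\nabla u|^2$ give
\[
K_{ab}^b=-9u_a,\qquad K_{ab}^cK_{ac}^b=(3+12-12)|\nabla u|^2,\qquad K_{ab}^cK_{ab}^c=(6+24+48)|\nabla u|^2 .
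\]
At $q$ we have $\triangle u=e_au_a$. Hence the first four terms of \eqref{SC} change by
\[
-18\triangle u+\big(18-81-\tfrac32-\tfrac{39}2\big)|\nabla u|^2=-18\triangle u-84|\nabla u|^2 .
\]
Next, at $q$ and modulo a multiple of $\delta_{ab}$,
\[
\tilde C_{ai}^b=C_{ai}^b+\sigma_{ij}(e_a)v_j^b+e_a(v_i^b)+2\omega_j(e_a,v_i)v_j^b .
\]
Contract with $2\omega^i_{ab}$. The term containing $\sigma$ drops out by \eqref{norm}, so the fifth term of \eqref{SC} changes by $-6\triangle u-12|\nabla u|^2$. This proves \eqref{Slaw}. With $f=e^{4u}$ it reads $\tilde S=f^{-3/2}Lf$, which together with $Vol_{\tilde\eta}=f^{5/2}Vol_\eta$ gives \eqref{cov}.
\end{proof}

\section{The asymptotic expansion in dimension seven}

\subsection{Parabolic normal coordinates}\label{coords}
We follow the construction of \cite{JL3,Kunk}. Fix a frame at $q$. For small $(x,z)$ let $\gamma$ be the curve starting at $q$ with $\dot\gamma(\tau)=x^ae_a+2\tau z^i\xi_i$, where the frame is parallel along $\gamma$. The map $(x,z)\mapsto\gamma(1)$ has invertible differential at $0$ and sends $\delta_\tau(x,z)$ to $\gamma(\tau)$. We obtain coordinates and a frame near $q$, which depend smoothly on the initial frame. If $\mathcal A$ denotes the matrix of connection forms, on $H$ or on $V$, then
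\[
\theta(P)=x,\qquad \eta(P)=2z,\qquad \mathcal A(P)=0.
\]
Cartan's formula gives
\begin{equation}\label{cartan}
\mathcal L_P\mathcal A=P\lrcorner R,\quad 
\mathcal L_P\theta^a=dx^a+(\mathcal Ax)^a+P\lrcorner\mathcal T^a,\quad 
\mathcal L_P\eta^i=2dz^i+2(\mathcal Az)^i+P\lrcorner\mathcal T^i .
\end{equation}
A subscript $(m)$ marks the part of order $m$ of a Taylor series, that is, the part on which $\mathcal L_P=m$. From now on $\sigma$ and $R$ stand for their values at $q$. We introduce the symmetric trace-free matrix $\Sigma=(\sigma_{ij}(x))$, which is linear in $x$. Comparing orders in \eqref{cartan} and using \eqref{tors}, we find
\begin{equation}\label{low}
\begin{gathered}
\mathcal A_{(1)}=0,\quad \mathcal A_{(2)}=\tfrac12R(x,dx),\quad \theta_{(1)}=dx,\quad\theta_{(2)}=0,\\
\eta_{(1)}=0,\quad\eta_{(2)}=\Theta,\quad \eta_{(3)}=\tfrac13(\Sigma\Theta-2\,d\Sigma\,z),\\
3\theta^a_{(3)}=(\mathcal A_{(2)}x)^a+T_{iab}(2z^idx^b-x^b\Theta^i),\\
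4\eta^i_{(4)}=(\Sigma\eta_{(3)})^i+2\la I_ix,\theta_{(3)}\ra+2(\mathcal A_{(2)}z)^i+2T^i_{jk}z^j\Theta^k
+(\nabla_x\sigma)_{ij}(x)\Theta^j-2z^j(\nabla_x\sigma)_{ij}(dx),
\end{gathered}
\end{equation}
with all tensors evaluated at $q$.

Now replace the vertical coordinates by
\[
y=e^{-\Sigma/3}z .
\]
This change preserves the filtration by order. In the rest of the section $F_\veps$, $\rho$, $\delta_\veps$ and $X_a$ refer to the coordinates $(x,y)$. Our test function is $f^\veps=\chi F_\veps$, where $\chi$ is a fixed cut-off function equal to $1$ near $q$.

\subsection{Evaluation of the constants}

\begin{thrm}\label{expansion}
On any compact seven-dimensional qc manifold the functions $f^\veps$ satisfy \eqref{expan}.
\end{thrm}
\begin{proof}
Put $s=|x|^2$, $t=2y$ and $D=(1+s)^2+|t|^2$, so that $F=D^{-2}$. By scale invariance we may evaluate the functional of $\eta_\veps=\veps^{-2}\delta_\veps^*\eta$ on $(\chi\circ\delta_\veps)F$.

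\emph{A) Reduction to invariant tensors.} On the support we have $\veps\rho\le C$. Expand the horizontal frame, the volume density and the scalar curvature of $\eta_\veps$ up to $\veps^2$. The remainders are, respectively,
\[
O(\veps^3\rho^3)X_b+O(\veps^3\rho^4)\partial_{y^i},\qquad O(\veps^3\rho^3),\qquad O(\veps^3\rho).
\]
The functions $F$, $X_aF$, $\partial_{y^i}F$ are bounded by $C(1+\rho)^{-m}$ with $m=8,9,10$. Hence the remainders contribute at most $C\veps^3\int(1+\rho)^{-15}=O(\veps^3)$ to each integral in \eqref{func}. Removing the cut-off and integrating over the whole group costs $O(\veps^8)$.

The group $SO(4)$ acts on $H_q$, and on $V_q\cong\Lambda^+$, and it preserves $F$. By \eqref{low}, the coefficient of $\veps$ in each integral is an invariant linear form in $\sigma$. It vanishes, because $-\mathrm{id}\in SO(4)$ changes the sign of $\sigma$. The coefficient of $\veps^2$ is a quadratic form in $\sigma$ plus an invariant linear form in the tensors $R_{abcd}$, $T_{iab}$, $T^i_{jk}$, $\nabla_{e_a}\sigma$. To compute it we may therefore replace these four tensors by their $SO(4)$-averages.

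Recall that $\Lambda^2H=\Lambda^+\oplus\Lambda^-$ and $S^2H=\mathbb R\oplus(\Lambda^+\otimes\Lambda^-)$. Thus the averages of $(T_{iab})\in\Lambda^+\otimes S^2H$ and of $\nabla\sigma\in H\otimes H\otimes S^2_0\Lambda^+$ vanish, and that of $T^i_{jk}$ is a multiple of $\epsilon_{ijk}$. The average of $R$ is a combination of the identity and the Hodge star of $\Lambda^2H$. The first Bianchi identity restricted to $H$ is $R^a{}_b\wedge\theta^b=2T_{iab}\,\omega_i\wedge\theta^b$. Its wedge product with $\theta^a$ is zero since $T_{iab}$ is symmetric, so the Hodge star does not occur. We may thus take
\[
R(X,X')X''=\kappa\big(\la X',X''\ra X-\la X,X''\ra X'\big),\qquad S(q)=12\kappa-|\sigma|^2 .
\]

\emph{B) The integrands.} Let $A=1+\frac13\Sigma+\frac1{12}\Sigma^2$. Up to order three for $\theta$ and order four for $\eta$, \eqref{low} now becomes
\begin{align*}
\theta&=dx+\tfrac\kappa6\big(\la x,dx\ra x-s\,dx\big),\\
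\eta&=A\Big[dz+\big(1-\tfrac{\kappa s}{12}\big)\vartheta-\big(\tfrac23-\tfrac1{18}\Sigma\big)d\Sigma\,z+\zeta\Big]\\
&=Ae^{\Sigma/3}\Big[dy+\big(e^{-\Sigma/3}-\tfrac{\kappa s}{12}\big)\vartheta-\big(\tfrac13d\Sigma-\tfrac29\Sigma\,d\Sigma+\tfrac16d\Sigma\,\Sigma\big)y+\zeta\Big].
\end{align*}
Here $\zeta^i=\frac12(\mathcal A_{(2)}z)^i+\frac12T^i_{jk}z^j\Theta^k$ has order four. It satisfies $z^i\zeta^i=0$, and its matrix of $dz$-coefficients is trace-free, so it affects neither $dD|_H$ nor the volume to the order considered. Passing to $\eta_\veps$ replaces $\Sigma$ by $\veps\Sigma$ and $\kappa$ by $\veps^2\kappa$. Since $\operatorname{tr}\Sigma=0$, the volume density is
\[
1+\veps^2v_2+\cdots,\qquad v_2=\tfrac1{36}\operatorname{tr}\Sigma^2-\tfrac12\kappa s .
\]
For $y,y'\in\mathbb R^3$ write $I_y=y^iI_i$ and $\sigma_{y,y'}=y^iy'^j\sigma_{ij}\in\mathbb R^4$. In $dD=4(1+s)\la x,dx\ra+8\la y,dy\ra$ we eliminate $dy$ by the equation $\eta_\veps=0$ and express $dx$ through the horizontal coframe. The components of the horizontal gradient of $D$ are then $d_0+\veps d_1+\veps^2d_2+\cdots$, where
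\[
d_0=4(1+s)x-8I_yx,\quad d_1=\tfrac83\big(I_{\Sigma y}x+\sigma_{y,y}\big),\quad
d_2=-\tfrac49\big(I_{\Sigma^2y}x+\sigma_{y,\Sigma y}\big)-\tfrac23\kappa s\,I_yx .
\]
We have $\la I_yx,I_{y'}x\ra=s\la y,y'\ra$ and $\la\sigma_{y,y'},x\ra=\la\Sigma y,y'\ra$. Hence $|d_0|^2=16sD$ and, modulo terms odd in $y$,
\[
w_2:=|d_1|^2+2\la d_0,d_2\ra\equiv\tfrac{32}9(3s-1)|\Sigma y|^2+\tfrac{64}9|\sigma_{y,y}|^2+\tfrac{32}3\kappa s^2|y|^2 .
\]
The averages of $\operatorname{tr}\Sigma^2$, $|\Sigma y|^2$ and $|\sigma_{y,y}|^2$ over the spheres in $x$ and in $y$ are $\frac14s|\sigma|^2$, $\frac1{12}s|y|^2|\sigma|^2$ and $\frac2{15}|y|^4|\sigma|^2$. So the averages of $v_2$ and $w_2$ are
\[
\bar v_2=\Big(\frac{|\sigma|^2}{144}-\frac\kappa2\Big)s,\qquad
\bar w_2=\Big(\frac2{27}(3s^2-s)|t|^2+\frac8{135}|t|^4\Big)|\sigma|^2+\frac83\kappa s^2|t|^2 .
\]

\emph{C) Integration.} Polar coordinates in $x$ and $t$ and the substitution $|t|=(1+s)\tau$ show that $\int s^j|t|^{2k}D^{-m}$ is a fixed multiple of the product of Beta functions
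\[
\mathrm B\big(k+\tfrac32,\,m-k-\tfrac32\big)\,\mathrm B(j+2,\,2m-2k-j-5).
\]
In terms of $N=\int D^{-5}$ this gives
\begin{gather*}
\int sD^{-5}=\int s^2D^{-5}=\frac N2,\qquad \int D^{-4}=4N,\\
\int s|t|^2D^{-6}=\int s^2|t|^2D^{-6}=\frac{3N}{20},\qquad \int|t|^4D^{-6}=\frac{3N}4 .
\end{gather*}
Up to $O(\veps^3)$, the numerator in \eqref{func} is therefore
\begin{multline*}
24\int D^{-6}\big[16sD+\veps^2(\bar w_2+16sD\bar v_2)\big]+\veps^2S(q)\int D^{-4}\\
=192N+\veps^2N\Big[\Big(\frac85|\sigma|^2+\frac{48}5\kappa\Big)+\Big(\frac43|\sigma|^2-96\kappa\Big)+\big(48\kappa-4|\sigma|^2\big)\Big]
=192N\Big[1-\veps^2\Big(\frac{|\sigma|^2}{180}+\frac\kappa5\Big)\Big],
\end{multline*}
and the denominator is
\[
\Big(\int D^{-5}(1+\veps^2\bar v_2)\Big)^{4/5}=N^{4/5}\Big[1+\veps^2\Big(\frac{|\sigma|^2}{360}-\frac\kappa5\Big)\Big].
\]
In the quotient the terms containing $\kappa$ cancel. Since $\Lambda=192N^{1/5}$ and $\frac1{180}+\frac1{360}=\frac1{120}$, we obtain \eqref{expan}.
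\end{proof}

\begin{rmrk}
By Proposition~\ref{conflaw}, each function $S^h-\gamma|\sigma|^2$, $\gamma\in\mathbb R$, extends the qc scalar curvature and obeys \eqref{Slaw}. The definition \eqref{defS} selects $\gamma=1$. For general $\gamma$ the computation above gives the coefficient $\frac1{80}-\frac\gamma{48}$ in place of $-\frac1{120}$, so Theorem~\ref{mainth} holds, with the same proof, for every $\gamma>3/5$. For non-integrable structures and $\gamma\le3/5$, in particular for $S^h$ itself, we do not know whether it holds.
\end{rmrk}

\section{Proof of the main theorem}

For structures with a Biquard connection the next proposition is Wang's theorem \cite{Wei}. The argument, which goes back to Jerison and Lee \cite{JL1}, does not need integrability, as we now check.

\begin{prop}\label{exist}
If $M$ is a compact connected qc manifold with $\lambda(M)<\Lambda$, then $\lambda(M)$ is attained by a smooth positive function.
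\end{prop}
\begin{proof}
We may assume $n=1$. For $2<r<2^*$, Subsection~\ref{operator} provides a smooth positive minimizer $u_r$ of $\int uLu$ under the constraint $\|u\|_r=1$. It solves $Lu_r=\lambda_ru_r^{r-1}$. The minima $\lambda_r$ are bounded, and along a sequence $r\to2^*$ they converge to some $\lambda'\le\lambda(M)$. If $m_r=\max u_r$ stays bounded, the Harnack inequality and the interior estimates give a subsequence converging to a smooth positive minimizer.

Suppose $m_r\to\infty$. Take the coordinates $(x,z)$ of Subsection~\ref{coords} at a maximum point, and put $\veps=m_r^{1-r/2}$ and $v_r=m_r^{-1}u_r\circ\delta_\veps$. With respect to the structures $\veps^{-2}\delta_\veps^*\eta$,
\[
Lv_r=\lambda_rv_r^{r-1},\qquad 0<v_r\le v_r(0)=1,\qquad \int v_r^r\le\veps^{-Q}m_r^{-r}\le1 .
\]
By \eqref{low} and the compactness of the frame bundle, the rescaled frames converge in $C^\infty_{loc}$ to the flat one. Hence, for $\phi$ supported in a fixed ball, the subelliptic estimate $\|\phi\|_{H^{1/2}}\le C(\|\nabla\phi\|_2+\|\phi\|_2)$ holds with $C$ independent of $r$. Together with the Caccioppoli inequality, it shows that a subsequence of $v_r$ converges in $L^2_{loc}$ to a function $v$ with $\nabla v\in L^2_{loc}$. It also gives a uniform Sobolev inequality with an exponent greater than $2$, so Moser iteration yields $1=v_r(0)\le C\|v_r\|_{L^2(B_1)}$. Thus $0<\|v\|_{2^*}\le1$ and $L_0v=\lambda'v^p$ weakly.

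Let $\chi_R=\chi\circ\delta_{1/R}$, where $\chi$ is a cut-off function equal to $1$ near $0$. Testing with $\chi_R^2v$ and using (S4), we get
\[
\Lambda\|\chi_Rv\|_{2^*}^2\le b\int|\nabla(\chi_Rv)|^2=\lambda'\int\chi_R^2v^{2^*}+b\int v^2|\nabla\chi_R|^2 .
\]
By H\"older's inequality the last term tends to zero as $R\to\infty$. Hence $\Lambda\le\lambda'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainth}]
On the sphere the standard structure is a minimizer \cite{IMV2}. Let $M$ be not qc conformal to $\Sph$. If $n=1$ and $\sigma(q)\ne0$ at some point, then $\lambda(M)<\Lambda$ by Theorem~\ref{expansion}. Otherwise $M$ has a Biquard connection. If it is not locally spherical, $\lambda(M)<\Lambda$ by \cite[Theorem~1.1]{IP}. If it is locally spherical, then either $\lambda(M)\le0<\Lambda$, or Theorem~\ref{unif} c) and Proposition~\ref{strict} apply. In each case Proposition~\ref{exist} supplies the minimizer.
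\end{proof}

\section{Compactness of the set of solutions}

We use \cite[Theorem~1.1]{LS}: \emph{every smooth positive solution of $L_0v=\beta v^p$ on $\QH$ is a left translate of some $F_\veps$.} For a family of metrics of bounded volume, the finite energy case \cite{IMV3} suffices in what follows. Playing a Pohozaev identity against the mass is the method of \cite{Sch2,LZ}; see \cite{AHP,ATWZ} for CR manifolds. We begin with a local estimate.

\begin{lemma}\label{small}
Given $C_0$, there are $\tau\in(0,\frac18)$ and $C$ with the following property. If $0<v\le C_0$ solves $L_0v=\beta v^p$ in $B_R(y)$ and $v(y)\le2R^{2-Q}$, then $v\le CR^{2-Q}$ in $B_{\tau R/4}(y)$.
\end{lemma}
\begin{proof}
Put $l=\tau R$. Let $m$ be the maximum of $(l-d(\cdot,y))\,v^{2/(Q-2)}$ over $\overline{B_l(y)}$, attained at $y'$. Suppose $m\ge2$ and put $\mu=v(y')^{-2/(Q-2)}$. Then $c\le\mu\le\frac12(l-d(y',y))$, where the lower bound comes from $v\le C_0$. By the choice of $y'$ we have $v^{p-1}\le4\mu^{-2}$ in $B_\mu(y')$. The Harnack inequality, after a dilation, gives $v\ge c\mu^{-(Q-2)/2}$ in $B_{\mu/2}(y')$. As $L_0v\ge0$, comparison yields
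\[
v\ge c\mu^{(Q-2)/2}\big(d(\cdot,y')^{2-Q}-(R/2)^{2-Q}\big)\qquad\text{in }B_{R/2}(y')\setminus B_{\mu/2}(y').
\]
Whichever of the two regions contains $y$, we obtain $v(y)\ge c\,l^{2-Q}$ with $c$ independent of $\tau$. For small $\tau$ this contradicts the hypothesis. So $m<2$. Then $v^{p-1}\le16\,l^{-2}$ in $B_{l/2}(y)$, and the Harnack inequality gives $v\le Cv(y)$ in $B_{l/4}(y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{compact}]
We may take the constant to be $\beta$, so that the equation is $Lu=\beta u^p$. For a background metric with $S>0$, evaluation at a maximum point gives $\max u\ge c$. By the Harnack inequality and the interior estimates it remains to bound $u$ from above.

Suppose $\max u_k\to\infty$, with maximum points converging to $q$. We pass to the metric $\hat g$ and the chart of Subsection~\ref{mass}, which changes all $u_k$ by one fixed positive factor. Rescaling at these points and applying the classification, we find, along a subsequence, $x_k\to q$ and $\veps_k\to0$ such that
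\[
v_k=\veps_k^{(Q-2)/2}u_k(x_k\,\delta_{\veps_k}(\cdot))\longrightarrow F\ \text{ in }C^\infty_{loc},\qquad v_k\le C_0\ \text{ in }B_{2/\veps_k}.
\]
Let $R_k$ be the largest number in $(0,1/\veps_k]$ such that $v_k\le2F$ in $B_{R_k}$. Then $R_k\to\infty$, and we may assume $\veps_kR_k\to r\in[0,1]$. The functions $w_k=R_k^{Q-2}v_k\circ\delta_{R_k}$ satisfy
\[
L_0w_k=\beta R_k^{-2}w_k^p\ \text{ in }B_2,\qquad w_k\le2\rho^{2-Q}\ \text{ in }B_1 .
\]

\emph{A) The limit of $w_k$.} Given $\nu\in(0,1)$, choose $R$ with $F>\nu\rho^{2-Q}$ on $\partial B_R$. For large $k$ we have $u_k\ge\nu\veps_k^{(Q-2)/2}G_{x_k}$ on $\partial B_{R\veps_k}(x_k)$, hence outside this ball by comparison. So $w_k$ is locally bounded above and away from zero in $B_1\setminus\{0\}$. A subsequence converges smoothly there, and in $L^1(B_1)$, to a function $w$. Letting $\nu\to1$ and using \eqref{green}, we get $w\ge\rho^{2-Q}+r^{Q-2}\psi(0,\delta_r(\cdot))$.

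Since $v_k\le2F$, dominated convergence shows that $L_0w_k$ tends in $B_1$ to $\beta\int F^p$ times the Dirac mass at $0$. The same argument with $F$ in place of $v_k$ shows that this distribution is $L_0\rho^{2-Q}$. Therefore
\begin{equation}\label{limit}
w=\rho^{2-Q}+\varphi,\qquad L_0\varphi=0\ \text{ in }B_1,\qquad \varphi\ge r^{Q-2}\psi(0,\delta_r(\cdot)).
\end{equation}

\emph{B) The Pohozaev identity.} For a function $f$ put $J(f)=\big(Pf+\frac{Q-2}2f\big)\nabla f-\frac12|\nabla f|^2P$. From $[X_a,P]=X_a$ and $\dv P=Q$ we get $\dv J(f)=\big(Pf+\frac{Q-2}2f\big)\triangle f$. Hence
\[
J(w_k)+\frac{\beta}{2^*b}R_k^{-2}w_k^{2^*}P
\]
is divergence free in $B_1$. In the limit, $J(w)$ has zero flux through $\partial B_s$ for $0<s<1$. The flux of $J(\rho^{2-Q})$ is independent of $s$ and homogeneous of degree $2-Q$, so it vanishes. By \eqref{limit} the flux of $J(w)$ is then $-\frac{(Q-2)a_0}{2b}\varphi(0)+O(s)$. Thus $\varphi(0)=0$.

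By Theorem~\ref{unif} c), $\psi(0,0)>0$, so \eqref{limit} forces $r=0$. Then $\varphi\ge0$, and the Harnack inequality gives $\varphi\equiv0$.

\emph{C) The contradiction.} As $r=0$, for large $k$ we have $R_k<1/\veps_k$, and $v_k=2F$ at some point $\delta_{R_k}(y_k)$ with $\rho(y_k)=1$. Thus $w_k(y_k)\to2$, and we may assume $y_k\to y$. By Lemma~\ref{small} the $w_k$ are uniformly bounded in a fixed neighborhood of $y$, so a subsequence converges uniformly near $y$. The limit is continuous, equals $2$ at $y$, and equals $\rho^{2-Q}$ inside $B_1$. Since $\rho(y)=1$, this is impossible.
\end{proof}

\end{document}
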